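\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The optimal complexity of subspace proximal gradient methods\\ on nonseparable composite problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the worst-case complexity of finding an $\epsilon$-stationary point of a nonconvex function $f+\psi$ on $\R^n$ when each iteration uses the gradient of $f$ and the proximal operator of $\psi$ only along a $p$-dimensional subspace. We first sharpen the rate of the stochastic coordinate proximal gradient method of Necoara and Chorobura. The dependence on the curvature becomes linear, second derivatives and bounded level sets are not needed, and $\psi$ may contain any nonsmooth convex term of rank less than $p$. For $L$-smooth problems with initial gap $\Delta$ this gives $\mathcal O((n/p)L\Delta/\epsilon^2)$ iterations. We then prove that no randomized algorithm does better, even if it sees the whole objective on each subspace, provided that $p\le n/2$ and $n-p\ge15$. No relation between $n$ and $\epsilon$ is required. The same construction shows that gradient descent is optimal in every fixed dimension $n\ge8$. This fails for $n=3$, where $\mathcal O(\epsilon^{-12/7})$ queries suffice.
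\end{abstract}

\section{Introduction}
We study the composite problem
\begin{equation}\label{prob}
F^*=\inf_{x\in\R^n}F(x):=f(x)+\psi(x),
\end{equation}
in which both terms may be nonconvex and nonseparable. The methods of interest choose a matrix $U\in\R^{n\times p}$ at each iteration, evaluate the sketch $U^T\nabla f(x)$, and take a proximal step for $\psi$ along the range of $U$. We ask how many such iterations are needed to find an $\epsilon$-stationary point, that is, a point with $\|\nabla F(x)\|\le\epsilon$. Throughout, $\Delta$ is an upper bound on $F(x_0)-F^*$. When $\nabla F$ is $L$-Lipschitz we write
\[
T=L\Delta/\epsilon^2 .
\]

\noindent\textit{State of the art}. For $\psi=0$, random coordinate and random subspace methods need $\mathcal O(nT/p)$ iterations; see \cite{Nes,KBDT,CFS} for analyses of this type. For nonseparable $\psi$, Necoara and Chorobura \cite{NC} introduced the stochastic coordinate proximal gradient method (SCPG). Their Theorem 1 assumes that $\psi$ is twice continuously differentiable and that the level set is bounded. It gives, with high probability,
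\begin{equation}\label{old}
\min_{k\le K}\|\nabla F(x_k)\|^2=\mathcal O\Big(\frac{H_{F,\max}^2\,\Delta}{\alpha^2\,\eta_{\min}K}\Big).
\end{equation}
Here $\alpha$ measures the quality of the sketch, $\eta_{\min}$ is a stepsize margin, and $H_{F,\max}$ bounds the Frobenius norm of a regularized sketched Hessian of $\psi$. The sequel \cite{CN} obtains a bound of the same form for blocks of coordinates. Random subspaces have also been used for problems with few constraints \cite{NT,NPT}.

\medskip
\noindent\textit{Previous work}. The known lower bounds that are linear in $T$, for algorithms that see function values, require the dimension to grow with $T$. Carmon et al.\ \cite{CDHS} prove that randomized first-order methods need $\Omega(T)$ queries when $n$ is at least of order $T^2$, up to a logarithm. Xia and Yuan \cite{XY} prove an $\Omega(nT)$ bound for exact function values when $n\gtrsim T\log T$. They ask whether linear dependence on $\Delta$ is optimal above some dimension threshold. Peng, Tang and Jia \cite{PTJ} allow sketches of the gradient. They prove an $\Omega(nT)$ bound on the total sketch size for deterministic methods when $T\le n/\log(en)$, and leave the randomized case open. None of these results covers proximal steps along subspaces.

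In fixed dimension, the complexity is $\Theta(\log T)$ for $n=1$ \cite{CBS} and, for deterministic methods, $\Theta(\sqrt T)$ for $n=2$ \cite{HZ}. Hollender and Zampetakis \cite{HZ} pose the case $n\ge3$ as an open problem, and $\mathcal O(T)$ is the best upper bound we know of there; see also \cite{ZSS}.

\medskip
\noindent\textit{Contributions}. Theorem \ref{thm:upper} replaces $H_{F,\max}^2/\eta_{\min}$ in \eqref{old} by a constant $\Lambda\le H_{F,\max}$, under weaker hypotheses. It also allows a nonsmooth convex term $g(Ax)$ in $\psi$, with a rate that depends on this term only through the rank of $A$. Our main result, Theorem \ref{thm:lower}, is a matching lower bound for all randomized algorithms. It holds for arbitrarily small $\epsilon$ in a fixed dimension. Thus it answers the questions of \cite{XY} (for exact oracles), \cite{PTJ} and \cite{HZ} in all dimensions $n\ge8$. The table summarizes the resulting complexities. The sublinear rates under a Kurdyka--\L ojasiewicz (KL) inequality are optimal as well (Corollary \ref{cor:kl}).

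\begin{center}\small
\begin{tabular}{|l|l|c|l|}
\hline
information per query & range & queries & result\\ \hline
sketch of $\nabla f$, and $\psi$ on the subspace & $p\le n/2$, \ $n-p\ge15$ & $\Theta(nT/p)$ & Corollary \ref{cor:opt}\\ \hline
sketch of the gradient ($\psi=0$) & $n\ge8$, \ $1\le p\le n$ & $\Theta(nT/p)$ & Corollary \ref{cor:opt}\\ \hline
value and gradient & $n=3$ & $\mathcal O(T^{6/7})$ & Theorem \ref{thm:three}\\ \hline
\end{tabular}
\end{center}

Several ingredients of the lower bound come from earlier work. Hiding a descent path in a background that slopes the other way goes back to Vavasis \cite{Vav}; see also \cite{BM,HZ}. The smoothing is one half of the Lasry--Lions regularization \cite{LL}. Comparison with a run on a truncated instance is standard \cite{WS,CDHS}, and \cite{XY} also reduces exact answers to linear measurements. The new ingredient is a hierarchy of hidden valleys, at doubly exponentially growing scales, that fits in a fixed dimension.

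\medskip
\noindent\textit{Content}. Section 2 contains the assumptions and Section 3 recalls the algorithm. The upper and lower bounds are proved in Sections 4 and 5, and Section 6 combines them. The lemmas are proved in the Appendix.

\section{Preliminaries}
Let $\mathcal U\subset\R^{n\times p}$ be the family of admissible matrices and let $\mathcal L=\{x:F(x)\le F(x_0)\}$.

\begin{assumption}\label{ass}
The following hold for problem \eqref{prob} and all $U\in\mathcal U$.
\begin{itemize}
\item[A.1:] $f$ is differentiable and $f(x+Ud)\le f(x)+\ip{U^T\nabla f(x)}{d}+\frac{L_U}{2}\|d\|^2$ for all $x,d$.
\item[A.2:] $\psi(x)=\psi_0(x)+g(Ax)$, where $g$ is proper, closed and convex, $A$ is a matrix of rank $r$, and $\psi_0$ is differentiable. Whenever $x$ and $x+Ud$ lie in $\mathcal L$,
\[\psi_0(x+Ud)\le\psi_0(x)+\ip{U^T\nabla\psi_0(x)}{d}+\tfrac{M_U}{2}\|d\|^2 .\]
\item[A.3:] $F(x_0)<\infty$ and $F^*>-\infty$.
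\end{itemize}
\end{assumption}

For a constant $\Lambda>0$, fixed in the next section, put
\[
\mu_x(u)=\ip{\nabla(f+\psi_0)(x)}{u}+\tfrac\Lambda2\|u\|^2+g(Ax+Au)-g(Ax),\qquad
\mathcal D(x)^2=-2\Lambda\min_{u\in\R^n}\mu_x(u).
\]
The stationarity measure $\mathcal D$ is taken from \cite{KNS}. It equals $\|\nabla F(x)\|$ when $g=0$, and in general it dominates the norm of the proximal gradient mapping.

We use the Chernoff bound in the following form (cf.\ \cite[Lemma 6]{NC}). If each of $K$ successive events has conditional probability at least $\pi$ given the past, then at least $\pi K/2$ of them occur with probability at least $1-e^{-\pi K/8}$. We also need two facts about the sphere.

\begin{lemma}\label{lem:sphere}
Let $v$ be uniform on the unit sphere of $\R^m$ and let $\varrho>0$.
\begin{itemize}
\item[(i)] If $\Pi$ is the orthogonal projector onto a fixed subspace of dimension $\nu\ge1$, then $\PP[\|\Pi v\|\le\varrho]\le(e\varrho^2m/\nu)^{\nu/2}$.
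\item[(ii)] Let $V_1\subseteq\dots\subseteq V_Q$ be subspaces such that $V_1$ is fixed and each $V_{l+1}$ is a measurable function of the projections of $v$ onto $V_1,\dots,V_l$. If $V_Q$ always has codimension at least $\max\{13,m/3\}$, then $\PP[\operatorname{dist}(v,V_Q)\le\varrho]\le(3\varrho)^{13}$.
\end{itemize}
\end{lemma}

\section{The stochastic coordinate proximal gradient algorithm}
We analyze the method of \cite{NC}, with the stepsize rule given there for general $\psi$.

\begin{center}
\fbox{\parbox{0.88\textwidth}{
\textbf{Algorithm 1 (SCPG)}: Given $x_0$, for $k\ge0$ do:\\
1.\ Draw $U_k\in\mathcal U$ and choose $H_k>L_{U_k}$.\\
2.\ Find $d_k\in\arg\min_{d\in\R^p}\ \ip{U_k^T\nabla f(x_k)}{d}+\frac{H_k}{2}\|d\|^2+\psi(x_k+U_kd)$.\\
3.\ Set $x_{k+1}=x_k+U_kd_k$.}}
\end{center}

By A.1 and A.3 the subproblem is coercive, so it has a solution. Let $\Lambda>0$ be a constant with $H_k+M_{U_k}\le\Lambda$ for all $k$. The algorithm needs to know neither $\Lambda$ nor the decomposition of $\psi$. Our analysis compares $d_k$ with explicit trial steps, through the next lemma.

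\begin{lemma}\label{lem:descent}
Under Assumption \ref{ass}, $F(x_{k+1})-F(x_k)\le\min_d\bar m_k(d)\le0$, where
\[
\bar m_k(d)=\ip{\nabla(f+\psi_0)(x_k)}{U_kd}+\tfrac\Lambda2\|d\|^2+g(Ax_k+AU_kd)-g(Ax_k).
\]
\end{lemma}

\section{Convergence analysis: upper bounds}
\begin{theorem}\label{thm:upper}
Let Assumption \ref{ass} hold.
\begin{itemize}
\item[(i)] Suppose that $g=0$ and that, given the past, $\|U_k^T\nabla F(x_k)\|\ge\alpha\|\nabla F(x_k)\|$ with probability at least $1-\delta$. Then
\[
\PP\Big[\min_{k<K}\|\nabla F(x_k)\|^2\le\frac{4\Lambda\Delta}{\alpha^2(1-\delta)K}\Big]\ge1-e^{-(1-\delta)K/8}.
\]
\item[(ii)] Suppose that $r<p$, that $U_k$ has orthonormal columns, and that its range is uniformly distributed and independent of the past. Then
\[
\PP\Big[\min_{k<K}\mathcal D(x_k)^2\le 352\,\frac{n-r}{p-r}\cdot\frac{\Lambda\Delta}{K}\Big]\ge1-e^{-K/32}.
\]
\end{itemize}
\end{theorem}

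\begin{proof}
(i) By Lemma \ref{lem:descent}, iteration $k$ lowers $F$ by at least $\|U_k^T\nabla F(x_k)\|^2/(2\Lambda)$. The total decrease is at most $\Delta$, so the claim follows from the Chernoff bound.

(ii) In the same way, it suffices to show that, given the past, with probability at least $1/4$,
\begin{equation}\label{step}
F(x_k)-F(x_{k+1})\ge\frac{p-r}{44(n-r)\Lambda}\,\mathcal D(x_k)^2 .
\end{equation}
Write $\mu=\mu_{x_k}$, $b=\nabla(f+\psi_0)(x_k)$, $S=\operatorname{range}U_k$, $W=\operatorname{range}A^T$ and $\theta=\frac{p-r}{11(n-r)}$. By Lemma \ref{lem:descent}, the decrease is at least $-\min_S\mu$. The function $\mu$ is additive across $W\oplus W^\perp$. Hence $\mathcal D(x_k)^2/(2\Lambda)=\delta_1+\delta_2$, where $\delta_1=-\min_W\mu$ and $\delta_2=-\min_{W^\perp}\mu$. It remains to show that $\min_S\mu\le-\theta\max\{\delta_1,\delta_2\}$ with probability at least $1/4$.

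If $E$ is a fixed subspace of codimension $j\le r$, then $S\cap E$ is a uniformly distributed subspace of $E$ of dimension $p-j$. By Lemma \ref{lem:sphere}(i) and $e/11<1/4$, each fixed $v\in E$ satisfies
\begin{equation}\label{half}
\PP\big[\|\Pi_{S\cap E}v\|^2\ge\theta\|v\|^2\big]\ge1/2 .
\end{equation}
If $\delta_2\ge\delta_1$, take $E=W^\perp$ and $v=\Pi_Eb$. Then $\delta_2=\|v\|^2/(2\Lambda)$ and $\min_{S\cap E}\mu=-\|\Pi_{S\cap E}v\|^2/(2\Lambda)$, so \eqref{half} gives the claim.

If $\delta_1>\delta_2$, let $v\ne0$ minimize $\mu$ on $W$. Take $E=W^\perp\oplus\R v$ and $u=\Pi_{S\cap E}v$. Then $u=\pi v+u'$, with $\pi=\|u\|^2/\|v\|^2\le1$ and $u'\in W^\perp$. By convexity of $g$,
\[
\mu(u)\le\pi\mu(v)+\ip{b}{u'}=-\pi\delta_1+\ip{b}{u'} .
\]
The reflection in $W$ preserves the law of $S$ and the value of $\pi$, and it changes the sign of $u'$. So by \eqref{half}, with probability at least $1/4$ we have both $\pi\ge\theta$ and $\ip{b}{u'}\le0$.
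\end{proof}

\begin{remark}
Under the hypotheses of \cite{NC}, take $g=0$ and let $M_U$ be the maximum of the largest eigenvalue of $U^T\nabla^2\psi\,U$ over $\operatorname{conv}\mathcal L$. Then one can choose $\Lambda\le H_{F,\max}$. Optimality at a minimizer gives $M_U\ge-L_U$, so $H_{F,\max}\ge\eta_{\min}$ for $H_k=L_{U_k}+\eta_{U_k}$. Hence (i) is never worse than \eqref{old}. The condition $r<p$ in (ii) is sharp: if $p\le r<n$ and $g$ is the indicator of $\{Ax_0\}$, the method almost surely never moves.
\end{remark}

\section{Complexity analysis: lower bounds}
We consider two oracles. A \emph{slice query} is an affine subspace of dimension at most $p$, and the answer is the entire restriction of $F$ to it. A \emph{first-order query} is a point $x$, and the answer is $(F(x),\nabla F(x))$. Algorithms are arbitrary measurable, adaptive and randomized rules. The output counts as one more query.

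\begin{theorem}\label{thm:lower}
There are absolute constants $c,C>0$ such that the following holds whenever $T=L\Delta/\epsilon^2\ge C$. Consider either of the settings
\begin{itemize}
\item[(i)] slice queries, with $1\le p\le n/2$, \ $n-p\ge15$ and $K\le c\,nT/p$;
\item[(ii)] first-order queries, with $n\ge8$ and $K\le c\,T$.
\end{itemize}
There is a random coercive function $F$ on $\R^n$, with $L$-Lipschitz gradient and $F(0)-F^*\le\Delta$, that satisfies
\begin{equation}\label{eb}
\|\nabla F(x)\|\le\epsilon\ \Longrightarrow\ F(x)-F^*\le\tfrac2L\|\nabla F(x)\|^2
\end{equation}
and has the following property. For every algorithm, with probability at least $9/10$, all points $x$ belonging to its first $K$ queries satisfy $F(x)-F^*\ge\Delta/8$ and $\|\nabla F(x)\|>\epsilon$.
\end{theorem}

The hard function descends along a hidden path of length proportional to $T$. The difficulty is that smoothness forces a deep valley to be wide, and an algorithm could follow its walls with long steps. We therefore cut the wide valleys into plateaus with dead ends. Each plateau contains a smaller copy of the construction, and the only way out is a thin corridor that leads to the next plateau at a random position.

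\subsection{The hard functions}
Write $m=n-1$ and $x=(t,z)\in\R\times\R^m$, and put $\kappa=10^{-3}$.

\begin{definition}
A \emph{track} consists of centers $c_i\in\R^m$, widths $w_i\ge0$ and integer end times $e_i\ge i$, for $0\le i\le N$, such that $c_0=0$ and
\begin{itemize}
\item[T.1:] $\|c_i-c_{i-1}\|\le\kappa$ and $w_i\le w_{i-1}+\kappa$ for $i\ge1$;
\item[T.2:] $\|c_j-c_i\|\le w_i$ whenever $i\le j\le\min\{e_i,N\}$.
\end{itemize}
\end{definition}

Define $\chi$ and $h$ by $\chi(0)=h(0)=0$, $\chi'(\tau)=\min\{\tau,40\}$ and $h'(\rho)=\min\{\rho,1\}$. Given a track, put $\omega_i(\rho)=h(\rho)+\frac12(\rho-w_i)_+^2$ and
\[
\varphi_i(t,z)=-2i+\chi(t-i)+\tfrac12(t-e_i)_+^2+\omega_i(\|z-c_i\|).
\]
Each $\varphi_i$ is convex and coercive, has a $2$-Lipschitz gradient, and attains its minimum $-2i$ at $(i,c_i)$. For a nonempty index set $I$ let
\[
G_I=\min_{i\in I}\varphi_i,\qquad F_I(x)=\max_y\big\{G_I(y)-2\|x-y\|^2\big\}.
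\]
We write $F_s=F_{\{0,\dots,s\}}$. Up to scaling, the hard function is $F=F_N$. An index $i\in I$ is \emph{active} for $F_I$ at $x$ if $\varphi_i(y)=G_I(y)$ at the maximizer $y$.

\begin{lemma}\label{lem:env}
The maximizer $y$ is unique and $G_I(x)\le F_I(x)\le G_I(y)$. The gradient $\nabla F_I$ is $4$-Lipschitz, and $\nabla F_I(x)=4(y-x)$ is a convex combination of the vectors $\nabla\varphi_i(y)$ with $i$ active. If $I'\subseteq I$ contains all active indices, then $F_{I'}(x)=F_I(x)$. Finally, $F(0)\le0$ and $F^*=-2N$.
\end{lemma}

The next lemma shows that the gradient is small only near the end of the track.

\begin{lemma}\label{lem:grad}
For every $x$, either $\|\nabla F(x)\|\ge1/6$ or $F(x)-F^*\le\frac12\|\nabla F(x)\|^2$.
\end{lemma}

We also need to bound the region in which a given index matters.

\begin{definition}
An index $a<i$ \emph{shelters} $i$ with span $D\ge1$ if
\[
\max\{e_i-a,\,w_i\}\le D,\qquad e_i+10\sqrt D\le e_a,\qquad \|c_i-c_a\|+w_i+10\sqrt D\le w_a .
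\]
\end{definition}

\begin{lemma}\label{lem:local}
Suppose that $i$ is sheltered with span $D_i$, and put $R_i=w_i+22\sqrt{D_i}$. If $i$ is the largest active index for some $F_s$ at $x$, then all active indices are at least $i-250D_i$, and $x$ lies in the box
\[
\mathcal B_i=\{(t,z):\ i-2R_i\le t\le e_i+2R_i,\ \|z-c_i\|\le R_i\}.
\]
\end{lemma}

\subsection{A random hierarchical track}
Let $\lambda$ be a sufficiently large absolute constant. For $k\ge-1$ put $\lambda_k=\lambda^{(5/4)^k}$ and $\ell_k=\lceil\lambda_k\rceil$. Define
\[
N_0=\ell_0,\qquad B_k=\lceil\lambda_k^{1.01}/N_{k-1}\rceil,\qquad N_k=\ell_k+B_kN_{k-1}\quad(k\ge1).
\]
By induction $N_k\le2\lambda_k^{1.01}$. For $k\ge1$ we also have $N_k\ge\lambda_k^{1.01}$, so $\sum_{k\ge1}\ell_k/N_k\le1/2$.

A \emph{block} of level $k$ is an interval of $N_k$ indices. Its first $\ell_k$ indices form its \emph{corridor}, and the last of these is its \emph{head}. For $k\ge1$ the corridor is followed by $B_k$ blocks of level $k-1$, its \emph{children}. Blocks of level $0$ are called \emph{leaves}.

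The whole range $\{0,\dots,N\}$ is the \emph{root}. It is a block of some level $k^*\ge1$, except that its corridor is the single index $0$ and that it may have any number of children between $1$ and $B_{k^*}$. Hence, given $N^*\ge\ell_0$, we can arrange that $N^*/2\le N\le N^*$. At least half of the indices $1,\dots,N$ lie in leaves, so the number $J$ of leaves satisfies $J\ge N/(2\ell_0)$.

Each block $P$ other than the root receives an independent vector $v_P\in\R^m$. It is uniform on the unit sphere in setting (i), and uniform in the unit ball in setting (ii). The root has center $0$, and a block $P$ of level $k$ has center
\[
C_P=C_{\mathrm{parent}(P)}+\tfrac14\kappa\ell_kv_P .
\]
If $i$ is the $\tau$-th index of the corridor of $P$, then $i-\tau$ is a head, and we put
\[
c_i=\Big(1-\frac\tau{\ell_k}\Big)c_{i-\tau}+\frac{\tau}{\ell_k}C_P,\qquad w_i=\frac{\tau\ell_{k-1}}{\ell_k}.
\]
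Also $c_0=0$ and $w_0=\ell_{k^*-1}$. If $i$ is the head of a block of level $k$, the root included, then $e_i$ is the last index of that block plus $\ell_{k-1}$. For all other indices $e_i=i$. Only the centers are random.

\begin{lemma}\label{lem:track}
For every choice of the vectors $v_P$, the following hold.
\begin{itemize}
\item[(a)] These data form a track.
\item[(b)] Every $i\ge1$ is sheltered with a deterministic span $D_i$, which equals $2N_1$ if $i$ lies in a leaf. If $i$ is the $\tau$-th index of its corridor, then $R_i\le80\max\{\tau,\lambda\}^{4/5}$.
\item[(c)] Let a leaf occupy $s+1,\dots,s+\ell_0$, and let $i>s+\ell_0$. There are a block $P$ beginning after $s$ and a number $\beta>0$, both deterministic, such that $\zeta=c_i-\beta v_P$ does not depend on $v_P$ and
\[R_i/\beta\le\tfrac13(i-s)^{-0.155}.\]
\end{itemize}
\end{lemma}

By Lemmas \ref{lem:env}, \ref{lem:local} and \ref{lem:track}(b),
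\begin{equation}\label{agree}
F=F_s\quad\text{on the open set}\quad\R^n\setminus\textstyle\bigcup_{i>s}\mathcal B_i .
\end{equation}
The factor $n/p$ comes from the fact that a slice gives only linear information about the next leaf.

\begin{lemma}\label{lem:linear}
Let the leaf $P$ occupy $s+1,\dots,s+\ell_0$, and fix the vectors of all other blocks. Let $V\subseteq\R^m$ be a subspace containing every $c_l$ with $s-500N_1\le l\le s$. Then the restriction of $F_{s+\ell_0}$ to $\R\times V$ depends on the unit vector $v_P$ only through its projection onto $V$.
\end{lemma}

\subsection{Proof of Theorem \ref{thm:lower}}
Fix the random seed of the algorithm, and let it make infinitely many queries. Put $Q=\max\{1,\lfloor n/(2000N_1p)\rfloor\}$ in setting (i) and $Q=1$ in setting (ii). Let the $j$-th leaf occupy $s_j+1,\dots,s_j+\ell_0$, and put $s_{J+1}=N$. A query \emph{touches} $i$ if it meets $\mathcal B_i$.

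\medskip
\noindent\textit{Step 1: phases}. We divide the run into phases, starting with phase $1$. Phase $j\le J$ lasts for at most $Q$ queries.
\begin{itemize}
\item If one of its queries touches an index larger than $s_j+\ell_0$, the phase ends with that query. Let $i$ be the largest index touched and put $Y_j=i-s_j$. The next phase is the least $j'$ with $s_{j'}\ge i$. Note that $j'\le j+Y_j$.
\item Otherwise phase $j+1$ begins after $Q$ queries, and $Y_j=0$.
\end{itemize}
We also put $Y_j=0$ if phase $j$ is skipped. Phase $J+1$ never ends. We shall prove that
\begin{equation}\label{loss}
\E[Y_j]\le1/100\qquad\text{for every }j\le J.
\end{equation}

\noindent\textit{Step 2: an auxiliary run}. Fix $j$ and write $s=s_j$. In the auxiliary run the algorithm is answered with $F_s$, and phases are counted using only the boxes $\mathcal B_1,\dots,\mathcal B_s$, until phase $j$ begins. This count cannot skip $j$. The next $Q$ queries, which we call \emph{auxiliary}, are answered with $F_{s+\ell_0}$. The first auxiliary query depends only on the vectors of the blocks beginning at or before $s$. The others depend in addition only on the vector of the $j$-th leaf.

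Suppose that phase $j$ occurs in the true run. Then no index larger than $s$ was touched before it, since this would have sent the count beyond $j$. Within phase $j$, only the last query can touch an index larger than $s+\ell_0$. By \eqref{agree} and induction, the queries of phase $j$ are an initial segment of the auxiliary queries. Therefore, in all cases,
\begin{equation}\label{dom}
Y_j\le\max\big(\{0\}\cup\{i-s:\ i>s+\ell_0\text{ is touched by an auxiliary query}\}\big).
\end{equation}

\noindent\textit{Step 3: proof of \eqref{loss} in setting (i)}. Fix $i>s+\ell_0$. Write $c_i=\beta v_P+\zeta$ as in Lemma \ref{lem:track}(c), and condition on all vectors except $v_P$. Let $Z_l\subseteq\R^m$ be the projection of the $l$-th auxiliary slice onto the $z$-coordinates.

If $Q=1$, let $V_1$ be the linear span of $Z_1-\zeta$. It is fixed, and its codimension is at least $n-p-2\ge\max\{13,m/3\}$.

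If $Q\ge2$, let $V_l$ be the linear span of $\zeta$, of $Z_1,\dots,Z_l$, and of the centers listed in Lemma \ref{lem:linear}. Here $n\ge4000N_1$, so $\dim V_Q\le500N_1+2+2pQ\le n/2$, and the codimension is again at least $\max\{13,m/3\}$. If $P$ is not the $j$-th leaf, these subspaces are fixed. If it is, Lemma \ref{lem:linear} shows that the answer to the $l$-th auxiliary query is determined by that query and the projection of $v_P$ onto $V_l$.

In every case Lemma \ref{lem:sphere}(ii) applies. If an auxiliary query touches $i$, then $\operatorname{dist}(v_P,V_Q)\le R_i/\beta$. This has probability at most $(i-s)^{-13\cdot0.155}=(i-s)^{-2.015}$. By \eqref{dom}, $\E[Y_j]\le\sum_{D>\lambda}D^{-1.015}$, which is at most $1/100$ for large $\lambda$.

\medskip
\noindent\textit{Step 4: proof of \eqref{loss} in setting (ii)}. Condition on the vectors of the blocks beginning at or before $s$. This fixes the auxiliary query $(t,z)$. Since $m\ge7$, Lemma \ref{lem:track}(c) and a comparison of volumes give
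\begin{equation}\label{ball}
\PP[\|z-c_i\|\le2R_i]\le(2R_i/\beta)^m\le(i-s)^{-1.085}\qquad(i>s+\ell_0).
\end{equation}
For $D$ a power of two, let $I_D$ be the set of $i>s+\ell_0$ with $D\le i-s<2D$ and $i-2R_i\le t\le e_i+2R_i$. This set is empty unless $D>\lambda/2$.

Among the indices of $I_D$ that are not heads, if there are any, let $i^*$ have the largest $R_i$. All of them lie within $4R_{i^*}$ of $i^*$. By T.1, touching any of them implies $\|z-c_{i^*}\|\le2R_{i^*}$.

The time intervals of the boxes of the heads of level $k$ are translates of one another, by at least $N_k$. By Lemma \ref{lem:track}(b) their length is less than $2N_k$. So $I_D$ contains at most two heads of each level. Only levels with $\ell_k<2D$ occur, and there are at most $\log_2(2D)$ of them. By \eqref{dom} and \eqref{ball},
\[
\E[Y_j]\le\sum_{D=2^l>\lambda/2}2D\,\big(1+2\log_2(2D)\big)\,D^{-1.085},
\]
which is at most $1/100$ for large $\lambda$.

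\medskip
\noindent\textit{Step 5: conclusion}. By \eqref{loss} and Markov's inequality, $\sum_jY_j\le J/10$ with probability at least $9/10$. Assume this, and let $J\ge4$ and $K\le QJ/10$. After $K$ queries the current phase $j$ satisfies $j\le1+K/Q+J/10\le1+J/5$. Every index touched so far is therefore at most
\[
s_j+\ell_0\le N-(J-j)\ell_0\le N-J\ell_0/2\le3N/4 .
\]
By \eqref{agree}, all queried points satisfy $F(x)\ge-3N/2=F^*+N/2$.

Finally, let $\varrho=25\epsilon/L$, $a=L\varrho^2/4$ and $N^*=\Delta/(2a)=2T/625$, and replace $F$ by $aF(\cdot/\varrho)$. For $C$ large we have $N^*\ge\ell_0$ and $J\ge4$. The new gradient is $L$-Lipschitz, the initial gap is at most $2aN\le\Delta$, and the queried points have gap at least $aN/2\ge\Delta/8$. Gradients are multiplied by $25\epsilon/4>6\epsilon$, so Lemma \ref{lem:grad} gives \eqref{eb}. Since $2\epsilon^2/L<\Delta/8$ for $T>16$, no queried point is $\epsilon$-stationary. As $J\ge N^*/(4\ell_0)$, and $Q\ge n/(4000N_1p)$ in setting (i), the condition $K\le QJ/10$ holds when $c$ is small enough. \qed

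\section{Optimal rates}
\subsection{Sublinear convergence}
Let $\nabla f$ be $L_f$-Lipschitz and $\nabla\psi$ be $L_\psi$-Lipschitz, and put $L=L_f+L_\psi$. A \emph{composite query} $(x,U)$, with $U\in\R^{n\times p}$, returns $f(x)$, $U^T\nabla f(x)$ and the whole function $d\mapsto\psi(x+Ud)$. One iteration of SCPG uses one such query. The \emph{complexity} of a task is the least number of queries with which some randomized algorithm solves it, with probability at least $2/3$, on every instance of the class.

\begin{corollary}\label{cor:opt}
Let $T\ge C$, for a large enough absolute constant $C$. Suppose that either
\begin{itemize}
\item[(a)] $1\le p\le n/2$ and $n-p\ge15$, or
\item[(b)] $\psi=0$, $n\ge8$ and $1\le p\le n$.
\end{itemize}
Then the complexity of finding an $\epsilon$-stationary point with composite queries is
\[
\Theta\Big(\frac np\cdot\frac{(L_f+L_\psi)\,\Delta}{\epsilon^2}\Big),
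\]
with absolute constants, and SCPG attains it.
\end{corollary}

\begin{proof}
Run SCPG with uniform subspaces and $H_k=2L$, so that $\Lambda=3L$ and $r=0$. By \eqref{step}, $\sum_k\E\|\nabla F(x_k)\|^2\le528\,nL\Delta/p$. By Markov's inequality, a uniformly chosen one among the first $\lceil1584\,nT/p\rceil$ iterates is $\epsilon$-stationary with probability at least $2/3$.

For the lower bound take $F$ from Theorem \ref{thm:lower}, and put $f=(L_f/L)F$ and $\psi=(L_\psi/L)F$. One slice query determines the answer to a composite query, so Theorem \ref{thm:lower}(i) proves (a). If (b) holds and (a) fails, then $n/p\le15$, and Theorem \ref{thm:lower}(ii) applies.
\end{proof}

Some restriction on $p$ is needed in (a). For $p=n$, SCPG is the proximal gradient method, whose rate does not involve $L_\psi$.

\subsection{Convergence under KL}
The exponent $q/(2-q)$ in \cite[Theorem 2(i)]{NC} cannot be improved either. For first-order methods, lower bounds of this kind were obtained in \cite{MKT}. The next result adds the factor $n/p$ and holds in fixed dimension.

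\begin{corollary}\label{cor:kl}
Let $1<q<2$. In case (a) or (b) of Corollary \ref{cor:opt}, replace the bound on the initial gap by the condition $F(x)-F^*\le\sigma\|\nabla F(x)\|^q$ on $\mathcal L$. If $T_q:=L\sigma^{2/q}\epsilon_F^{1-2/q}\ge9C$, then the complexity of finding $x$ with $F(x)-F^*\le\epsilon_F$ is $\Theta(nT_q/p)$, with constants depending only on $q$. SCPG attains it.
\end{corollary}

\begin{proof}
Put $\Delta_k=F(x_k)-F^*$, $\xi=2/q-1$ and $a=p/(132\,nL\sigma^{2/q})$. Whenever \eqref{step} holds, $\Delta_k-\Delta_{k+1}\ge a\Delta_k^{1+\xi}$. By convexity of $u\mapsto u^{-\xi}$, this gives $\Delta_{k+1}^{-\xi}\ge\Delta_k^{-\xi}+\xi a$. Hence $\Delta_K\le(\xi aK/8)^{-1/\xi}$ with probability at least $1-e^{-K/32}$, which proves the upper bound.

For the lower bound, argue as in Corollary \ref{cor:opt} with $\Delta=9\epsilon_F$ and $\epsilon=(\Delta/\sigma)^{1/q}$. Then $T\ge T_q/9$ and $\Delta/8>\epsilon_F$. On $\mathcal L$, property \eqref{eb} gives $F-F^*\le\Delta\min\{1,\|\nabla F\|/\epsilon\}^2\le\sigma\|\nabla F\|^q$, so the hard functions belong to the class.
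\end{proof}

\subsection{Dimension three}
For $n=3$ the trapping algorithm of \cite{HZ} has the same complexity $\mathcal O(T)$ as gradient descent. This suggests that Theorem \ref{thm:lower}(ii) might hold for all $n\ge3$. It does not. Our algorithm combines the random warm start of Aldous \cite{Ald} with a search on a coarse grid.

\begin{theorem}\label{thm:three}
For $n=3$ and $T\ge1$, a randomized algorithm finds an $\epsilon$-stationary point with $\mathcal O(T^{6/7})$ first-order queries, with probability at least $1-e^{-2}$.
\end{theorem}

\begin{proof}
Normalize so that $L=\epsilon=1$, $x_0=0$ and $\Delta=T$. The algorithm stops as soon as it finds a point with $\|\nabla F\|\le1$. Put $\Phi(x)=F(x)+\|x\|^2/(16T)$, whose gradient is $2$-Lipschitz. The set $\{\Phi\le\Phi(0)\}$ lies in the ball $\mathbb B$ of radius $4T$, where $\|\nabla\Phi-\nabla F\|\le1/2$. So, unless we stop, a step $x\mapsto x-\frac12\nabla\Phi(x)$ from this set lowers $\Phi$ by at least $1/16$, and $\Phi\le\Phi(x)$ along the step.

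Put $R=\lceil T^{6/7}\rceil$. Let $x_1$ minimize $\Phi$ among $0$ and $R$ uniform samples from $\mathbb B$. With probability at least $1-e^{-2}$, the set $\Omega=\{\Phi<\Phi(x_1)\}$ has volume at most $2\operatorname{vol}(\mathbb B)/R$. Assume this. After $64R$ gradient steps from $x_1$ we reach a point $x_2$ with $\Phi(x_2)\le\Phi(x_1)-4R$.

Consider the cubic grid of mesh $\sqrt R$ through $x_2$. Call a vertex $y$ \emph{low} if $\Phi(y)\le\Phi(x_1)-R$. For a low vertex, the half-ball $\{y+d:\|d\|<\sqrt R/2,\ \ip{\nabla\Phi(y)}{d}\le0\}$ lies in $\Omega$. These half-balls are disjoint, so there are $\mathcal O(T^3R^{-5/2})=\mathcal O(R)$ low vertices. With $\mathcal O(R)$ queries we explore all those that can be reached from $x_2$ through low vertices by moves of $\ell_\infty$-length at most $2\sqrt R$. Let $x_3$ be the best of them, and take gradient steps from $x_3$.

The resulting polygonal path stays in $\{\Phi\le\Phi(x_1)-4R\}$. For each point $y$ of the path, a grid cube containing $y$ has a vertex $y'$ with $\ip{\nabla\Phi(y)}{y'-y}\le0$. Then $\Phi(y')\le\Phi(y)+3R$, so $y'$ is low. Since the path is connected and starts at $x_3$, all these vertices have been explored. Hence $\Phi\ge\Phi(x_3)-3R$ on the path, and the algorithm stops within $48R$ further steps.
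\end{proof}

\section{Conclusions}
We have improved the rate of SCPG and shown that the new rate is optimal up to an absolute constant, with no relation required between the dimension and the accuracy. The constants in the lower bound are very large and we have not optimized them. The hard functions use a region of diameter of order $\Delta/\epsilon$, so there is no conflict with the faster algorithms known on a fixed cube \cite{Vav,BM}.

Three questions remain open. We do not know whether gradient descent is optimal for $4\le n\le7$, nor the exact complexity for $n=3$. We have not determined the dependence on $L_\psi$ when $p>n/2$ or $n-p<15$. Finally, our lower bounds do not apply to the convex case.

\appendix
\section*{Appendix}

\noindent\textit{Proof of Lemma \ref{lem:sphere}}. By \cite[Lemma 2.2(a)]{DG}, for $\nu<m$ and $0<b<1$ we have $\PP[\|\Pi v\|^2\le b\nu/m]\le\exp(\frac\nu2(1-b+\ln b))\le(eb)^{\nu/2}$. The bound $(eb)^{\nu/2}$ is trivial if $b\ge1$ or $\nu=m$. This proves (i).

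For (ii), build an orthonormal basis $u_1,\dots,u_m$ by extending a basis of $V_1$ to one of $V_2$, and so on. Each $u_l$ is a function of $\ip{v}{u_1},\dots,\ip{v}{u_{l-1}}$. By induction, given these numbers, the component of $v$ orthogonal to $u_1,\dots,u_{l-1}$ is uniform on a sphere in that complement. Hence $(\ip{v}{u_l})_{l\le m}$ is uniform on the unit sphere. Part (i), applied to its last $\nu=\lceil\max\{13,m/3\}\rceil$ coordinates, gives the bound $\min\{1,(3\varrho)^\nu\}\le(3\varrho)^{13}$. \qed

\medskip
\noindent\textit{Proof of Lemma \ref{lem:descent}}. Let $m_k(d)$ be the objective of the subproblem minus $\psi(x_k)$. By A.1, $F(x_k+U_kd)-F(x_k)\le m_k(d)$. Hence $F(x_{k+1})-F(x_k)\le\min m_k\le0$, and all iterates lie in $\mathcal L$. By A.2, $m_k(d)\le\bar m_k(d)$ whenever $x_k+U_kd\in\mathcal L$. It therefore suffices to show that $\bar m_k(d)<0$ implies $x_k+U_kd\in\mathcal L$.

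The function $u(s)=F(x_k+sU_kd)-F(x_k)$ is continuous on $[0,1]$, because $g$ is closed, convex and finite on the corresponding segment. By convexity of $g$, $u(s)\le s\,\bar m_k(d)+o(s)<0$ for small $s>0$. If $u(s)=0$ for some $s\in(0,1]$, then $x_k+sU_kd\in\mathcal L$ and $0=u(s)\le\bar m_k(sd)\le s\,\bar m_k(d)<0$, a contradiction. So $u(1)<0$. \qed

\medskip
\noindent\textit{Proof of Lemma \ref{lem:env}}. The function $\Gamma(y)=2\|y\|^2-G_I(y)=\max_{i\in I}\{2\|y\|^2-\varphi_i(y)\}$ is $2$-strongly convex, and $F_I(x)=\Gamma^*(4x)-2\|x\|^2$. So $y=\nabla\Gamma^*(4x)$ is unique and $\nabla F_I(x)=4(y-x)$. The function $x\mapsto\Gamma^*(4x)$ is convex with an $8$-Lipschitz gradient, so $\nabla F_I$ is $4$-Lipschitz. The inclusion $4x\in\partial\Gamma(y)=4y-\operatorname{conv}\{\nabla\varphi_i(y):i\text{ active}\}$ gives the convex combination.

If $I'$ contains the active indices, then $G_{I'}=G_I$ near $y$, so $y$ also maximizes the concave function that defines $F_{I'}(x)$. The inequalities $G_I(x)\le F_I(x)\le G_I(y)$ are immediate, and they show that $F$ is coercive and $F\ge-2N$. Finally, $\varphi_i(y)\le-2i+\|y-(i,c_i)\|^2$ gives $F(i,c_i)\le-2i$. \qed

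\medskip
\noindent\textit{Proof of Lemma \ref{lem:grad}}. Let $y=(t,z)$ be the maximizer for $F(x)$. By Lemma \ref{lem:env}, the first alternative holds if some unit vector has inner product at least $1/6$ with all active gradients $\nabla\varphi_i(y)$.

If $t\le-1/2$, then $\partial_t\varphi_i\le-1/2$ for all $i$. If $t\ge N+1/2$, then $\partial_t\varphi_i\ge1/2$ for all $i$. So assume $-1/2<t<N+1/2$. Put $j=\min\{N,\lceil t+3/2\rceil\}$ and $\rho=\|z-c_j\|$. Note that $-1/2<j-t<5/2$.

\smallskip
\emph{Case 1: $\rho<1/2$}. Here $\omega_j(\rho)\le\rho^2<1/4$. If $t\le N-3/2$, then $3/2\le j-t<5/2$, so
\[
\varphi_j(y)<-2t-2(j-t)+\tfrac12(j-t)^2+\tfrac14\le-2t-\tfrac{13}8 .
\]
For $i\le t+1/2$ we have $\varphi_i(y)\ge-2i\ge-2t-1$. Thus every active $i$ exceeds $t+1/2$ and has $\partial_t\varphi_i(y)<-1/2$.

If $t>N-3/2$, then $j=N$ and $\varphi_N(y)+2N<9/8+1/4<2$, so only $N$ is active. The function $\varphi_N$ is $1$-strongly convex on the convex set $\{t<N+1/2,\ \|z-c_N\|<1/2\}$, which contains its minimizer. Hence $F(x)+2N\le\varphi_N(y)+2N\le\frac12\|\nabla\varphi_N(y)\|^2=\frac12\|\nabla F(x)\|^2$.

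\smallskip
\emph{Case 2: $\rho\ge1/2$}. Put $u=(z-c_j)/\rho$ and $\xi=(1/20,u)$. Since $\|\xi\|<6/5$, it suffices to show that $\ip{\nabla\varphi_i(y)}{\xi}\ge1/5$ for every active $i$. Write $\rho_i=\|z-c_i\|$ and $b_i=\omega_i'(\rho_i)\le2\rho_i$. The vector $\nabla_z\varphi_i(y)$ has length $b_i$ and points along $z-c_i$.

Suppose first that $i\le t-40$, so that $\partial_t\varphi_i(y)=40+(t-e_i)_+$. If $\ip{z-c_i}{u}\ge0$, the inner product is at least $2$. Otherwise, by T.1 and T.2,
\[
\rho_i\le\|(z-c_i)-\rho u\|=\|c_j-c_i\|\le w_i+\kappa(j-e_i)_+\le w_i+\kappa(t-e_i)_++3\kappa .
\]
Then $b_i\le1+3\kappa+\kappa(t-e_i)_+$, and the inner product is at least $1-3\kappa$.

Suppose next that $i>t-40$. We claim that $i-t\le3+2\kappa b_i$. We may assume $i-t>1$. Then $i\ge1$ and $t<e_{i-1}$, and the inequality $\varphi_i(y)\le\varphi_{i-1}(y)$ together with T.1 gives
\[
i-t-\tfrac52\le\omega_{i-1}(\rho_{i-1})-\omega_i(\rho_i)\le\omega_i(\rho_i+2\kappa)-\omega_i(\rho_i)\le2\kappa(b_i+4\kappa).
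\]
This proves the claim. It follows that $|i-j|\le43+4\kappa\rho_i$, and so
\[
\|c_i-c_j\|\le43\kappa+4\kappa^2(\rho+\|c_i-c_j\|).
\]
As $\rho\ge1/2$, this yields $\|c_i-c_j\|\le\rho/10$. Therefore $b_i\ge0.45$ and $\ip{z-c_i}{u}\ge0.9\rho\ge0.8\rho_i$. We conclude that
\[
\ip{\nabla\varphi_i(y)}{\xi}\ge0.8\,b_i-\tfrac1{20}(3+2\kappa b_i)\ge0.79\cdot0.45-0.15>\tfrac15 .\qquad\qed
\]

\medskip
\noindent\textit{Proof of Lemma \ref{lem:local}}. Let $a$ shelter $i$ and write $D=D_i$. Let $y=(t',z')$ be the maximizer and put $\rho_l=\|z'-c_l\|$. Then $0\ge\varphi_i(y)-\varphi_a(y)=X+Y+Z$, where
\begin{align*}
X&=-2(i-a)+\chi(t'-i)-\chi(t'-a)+h(\rho_i)-h(\rho_a),\\
Y&=\tfrac12(t'-e_i)_+^2-\tfrac12(t'-e_a)_+^2,\qquad Z=\tfrac12(\rho_i-w_i)_+^2-\tfrac12(\rho_a-w_a)_+^2 .
\end{align*}
By convexity of $\chi$ and T.1, $X\ge-(i-a)(2+\kappa+\chi'(t'-a))$. So $X\ge-43D$, and $X>0$ if $t'<a-3$. Sheltering gives $t'-e_a\le t'-e_i-10\sqrt D$ and $\rho_a-w_a\le\rho_i-w_i-10\sqrt D$. So $Y,Z\ge0$. Moreover, $Y\ge50D$ if $t'\ge e_i+10\sqrt D$, and $Z\ge50D$ if $\rho_i\ge w_i+10\sqrt D$. It follows that
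\[
a-3\le t'<e_i+10\sqrt D,\qquad\rho_i<w_i+10\sqrt D .
\]
In particular, $t'\le e_a$, \ $t'-a\le11D$ and $\rho_a\le\min\{w_a,12D\}$. Hence
\[
\varphi_i(y)+2i\le\varphi_a(y)+2i=2(i-a)+\chi(t'-a)+h(\rho_a)\le500D .
\]
This implies $\chi(t'-i)\le500D$, so $t'\ge i-32\sqrt D$.

Every active $l$ satisfies $l\le i$ and $-2l\le\varphi_l(y)=\varphi_i(y)\le-2i+500D$. So $l\ge i-250D$. Since $\nabla\varphi_l$ is $2$-Lipschitz, we also get $\|\nabla\varphi_l(y)\|^2\le4(\varphi_l(y)+2l)\le2000D$. Lemma \ref{lem:env} now gives $\|x-y\|\le12\sqrt D$, and therefore $x\in\mathcal B_i$. \qed

\medskip
\noindent\textit{Proof of Lemma \ref{lem:track}}. (a) Let $P$ have level $k$. From the head of $P$ to its end, all centers lie within $\frac\kappa4\sum_{0\le l<k}\ell_l\le\frac\kappa2\ell_{k-1}$ of $C_P$. This is clear for heads, and the other centers are convex combinations of those. Applying this to the parent of $P$ shows that the corridor of $P$ joins two points at distance at most $\frac34\kappa\ell_k$. Together with $\ell_{k-1}/\ell_k\le\kappa$, this proves T.1. For the head $a$ of $P$ we obtain
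\begin{equation}\label{wander}
\|c_j-c_a\|\le2\kappa\ell_{k-1}=2\kappa w_a\qquad(a\le j\le\min\{e_a,N\}).
\end{equation}
This proves T.2, which is trivial for the other indices.

\smallskip
(b) Let $i$ be the $\tau$-th index of the corridor of a block $P$ of level $k$. Let $l$ be the least integer in $\{1,\dots,k\}$ with $\tau\le\ell_{l-1}/2$, and let $l=k+1$ if there is none. Put $D_i=2N_l$. Then
\[
10\sqrt{D_i}\le20\lambda_l^{0.505}\le\ell_{l-1}/4 .
\]
If $l\le k$, then $i$ is not a head, so $e_i=i$. In all cases $w_i\le\min\{\kappa\tau,\ell_{k-1}\}$ and $w_i\le D_i$.

If $l=k+1$, or if $P$ is a first child, let $a$ be the head of the parent of $P$. Then $w_a=\ell_k$ and $e_a-e_i\ge\ell_k-\ell_{k-1}$. Also $e_i-a\le N_{k+1}+\ell_{k-1}\le D_i$ if $l=k+1$, and $e_i-a=\tau\le D_i$ otherwise.

In the remaining case, let $a$ be the head of the block of level $l$ that ends at $i-\tau$. This block is the previous sibling of $P$ or a descendant of it. Then $w_a=\ell_{l-1}$, \ $e_a-e_i\ge\ell_{l-1}/2$ and $e_i-a\le N_l+\tau\le D_i$.

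In both cases \eqref{wander} gives $\|c_i-c_a\|+w_i\le w_a/2$, and $10\sqrt{D_i}\le w_a/4\le e_a-e_i$. So $a$ shelters $i$.

To bound $R_i$, note that $w_i\le2\tau\lambda_k^{-1/5}\le3\tau^{4/5}$ and $22\sqrt{D_i}\le44\lambda_l^{0.505}$. If $l=1$, then $\lambda_l^{0.505}\le\lambda^{4/5}$. If $l\ge2$, then $\tau>\lambda_{l-2}/2$ by the choice of $l$, and $\lambda_l^{0.505}\le\lambda_{l-2}^{4/5}\le(2\tau)^{4/5}$. Hence $R_i\le80\max\{\tau,\lambda\}^{4/5}$.

\smallskip
(c) Each $c_i$ is a linear combination of the vectors $v_P$ with deterministic nonnegative coefficients. Call a block \emph{fresh} if it begins after $s$.

Consider first a head $a>s$. Since $s$ is a head, the block of $a$ is fresh. Let $l$ be the level of the largest fresh block containing $a$. Its parent contains both $s$ and $a$, so $a-s\le N_{l+1}\le2\lambda_l^{1.2625}$. The coefficient of its vector in $c_a$ is
\begin{equation}\label{coef}
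\tfrac\kappa4\ell_l\ge\tfrac\kappa4\max\big\{\lambda,\ ((a-s)/2)^{0.79}\big\}.
\end{equation}

Now let $i>s+\ell_0$ be the $\tau$-th index of its corridor, and let $\beta$ be the largest coefficient of a fresh vector in $c_i$. The vector of the block that owns this corridor has coefficient $\kappa\tau/4$. Moreover, $c_i$ is a convex combination of the centers of two heads, both at least $i-\tau>s$, and one of them has weight at least $1/2$. We apply \eqref{coef} to that head. Distinguishing whether $\tau\le(i-s)/2$ or not, we get
\[
\beta\ge\tfrac\kappa{32}\max\{\tau,\ \lambda,\ (i-s)^{0.79}\}.
\]
By (b), $R_i/\beta\le C_1\beta^{-1/5}\le C_2(i-s)^{-0.158}$, where $C_1$ and $C_2$ do not depend on $\lambda$. Since $i-s>\lambda$, the claim follows for large $\lambda$. \qed

\medskip
\noindent\textit{Proof of Lemma \ref{lem:linear}}. Let $I$ be the set of indices in $[s-500N_1,\,s+\ell_0]$. We claim that $F_{s+\ell_0}=\min\{F_s,F_I\}$. The inequality $\le$ is clear. If the largest active index for $F_{s+\ell_0}$ at $x$ is at most $s$, then $F_{s+\ell_0}(x)=F_s(x)$ by Lemma \ref{lem:env}. Otherwise this index lies in $P$ and has span $2N_1$. By Lemma \ref{lem:local} all active indices then lie in $I$, so $F_{s+\ell_0}(x)=F_I(x)$. This proves the claim.

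The function $F_s$ does not depend on $v_P$. Let $v,v'$ be unit vectors with the same projection onto $V$. Some orthogonal map $O$ fixes $V$ pointwise and sends $v$ to $v'$. It fixes every $c_l$ with $l\in I$ and $l\le s$, in particular $c_s$ and the center of the parent of $P$. So it sends the centers indexed by $I$ for $v_P=v$ to those for $v_P=v'$. Hence $F_I(t,z)$ for $v_P=v$ equals $F_I(t,Oz)$ for $v_P=v'$, and $Oz=z$ when $z\in V$. \qed

\end{document}
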